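\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[T1]{fontenc}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title[Stability and mixing for two-phase flows without slip]{Logarithmic stability and Bressan's mixing problem for two-phase flows without slip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
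We study the pathlines of a velocity field $v$ of bounded variation which transports a density bounded from above and below, and whose vorticity is in $L^p$ for some $p>1$. This is the situation of a two-phase flow with phase change under the mass balance and the no-slip condition, where the interface may be rough and may change its topology. We prove that a perturbation of size $\varepsilon$ of the initial value or of $v$ changes the pathlines, on average, by at most
\[
C\,(1+K)\,\frac{(\log|\log\varepsilon|)^5}{|\log\varepsilon|},
\qquad
K=\int_0^T\big(|Dv|(\T^n)+\|\operatorname{curl}v\|_{L^p}\big)\,dt .
\]
In particular, mixing to scale $\varepsilon$ requires $K\ge|\log\varepsilon|^{1-o(1)}$, and the exponent $1$ is optimal. Thus the bound conjectured by Bressan holds for these discontinuous compressible flows, in every dimension, up to a power of $\log|\log\varepsilon|$.
\end{abstract}
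\maketitle

\section{Introduction}
Let $J=[0,T]$, let $\T^n$ be the flat torus of dimension $n\ge2$, and let $v:J\times\T^n\to\R^n$ be a velocity field. Its pathlines solve
\begin{equation}\label{IVP}
\dot x(t)=v(t,x(t))\ \text{ for } t\in J,\qquad x(0)=x_0 .
\end{equation}
If $v$ is Lipschitz continuous in $x$, Gronwall's lemma gives more than uniqueness. Two pathlines can get from distance $\varepsilon$ to a distance of order one only if $\int\|Dv\|_\infty\,dt$ is at least of order $|\log\varepsilon|$. Estimates of this kind tell us whether co-moving volumes are stable and how fast they can be mixed.

The velocity of a two-phase flow with phase change jumps at the interface. Bothe \cite{Bothe} proved that \eqref{IVP} is nevertheless uniquely solvable for every $x_0$, if the bulk velocities are Lipschitz and two physical conditions hold at the interface: mass is conserved, and the phases do not slip. His proof flattens a $\mathcal C^{1,2}$-interface, so its constants depend on the geometry, and it does not cover the breakup or coalescence of drops. With slip, uniqueness can fail \cite{BK}.

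If one is content with almost every $x_0$, much less regularity is needed. The theory of DiPerna and Lions \cite{DL} was extended by Ambrosio \cite{Amb} to $BV$ fields with absolutely continuous divergence. Phase change makes the divergence singular, and this case was settled by Bianchini and Bonicatto \cite{BB} for \emph{nearly incompressible} $BV$ fields, i.e.\ those which transport a density bounded from above and below; see also \cite{ABRV}. These results contain no rate.

The quantitative question was posed by Bressan \cite{Bressan}. He conjectured that a nearly incompressible flow which mixes two halves of the torus to scale $\varepsilon$ must satisfy
\begin{equation}\label{conj}
\int_0^T|Dv|(\T^n)\,dt\ \ge\ c\,|\log\varepsilon| .
\end{equation}
Crippa and De Lellis \cite{CDL} proved this, together with a stability estimate of order $1/|\log\varepsilon|$, with the norm of $Dv$ taken in $L^p$, $p>1$, or in $L\log L$. Had\v zi\'c, Seeger, Smart and Street \cite{HSSS} proved it for divergence free fields with the Hardy space norm. Neither norm allows $v$ to jump. Jumps are admitted in the work of Jabin \cite{Jabin}, which requires a jump set of finite measure, and \eqref{conj} is known for shear flows \cite{Coop} and for compositions of quarter turns of squares \cite{HSSS}. For general divergence free $BV$ fields, the lower bound for the mixing scale due to Huysmans and Said \cite{HS} involves a tower of exponentials. Very recently, Bou-Rabee and Cooperman \cite{BC} disproved \eqref{conj} by a flow of cost $O(|\log\varepsilon|/\log|\log\varepsilon|)$. Their construction rests on slip: one tangential jump does work on many scales at once.

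Our main result shows that the two conditions of \cite{Bothe}, mass balance and no-slip, nearly give the estimates of the Sobolev theory, whatever the interface looks like. For every nearly incompressible $BV$ field, mixing to a small scale $\varepsilon$ requires
\begin{equation}\label{intro}
\int_0^T\big(|Dv|(\T^n)+\|\operatorname{curl}v\|_{L^p}\big)\,dt\ \ge\ c\,\frac{|\log\varepsilon|}{(\log|\log\varepsilon|)^{5}},
\end{equation}
and the flow is stable at the corresponding rate; see Theorem~\ref{main} and Corollaries~\ref{flow} and~\ref{mix}. For potential flows the left-hand side is exactly Bressan's cost. The power of $|\log\varepsilon|$ is optimal, since divergence free fields can mix at cost $O(|\log\varepsilon|)$ in $W^{1,2}$ \cite{YZ}. We do not know whether the factor $(\log|\log\varepsilon|)^5$ can be removed.

The idea is to average $Dv$ over a hierarchy of cells in space-time which move with the fluid. A change in the direction of these averages, from a cell to its subcells, uses up part of the total variation. As long as the direction is nearly constant, there are three possibilities. If it is not symmetric, the vorticity controls the motion. If it has rank at least two, $Dv$ can hardly concentrate. Otherwise the fluid is being compressed or expanded along one axis, and the bounds on the density show that this cannot separate two particles.

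Several ingredients have earlier sources. Measuring the distance of two particles by the mass between them is the idea behind the functional in \cite{Bothe}. The stopping time argument is a corona decomposition in the sense of \cite{DS}. The role of rank-one matrices is familiar from \cite{Alberti,Amb}, a related martingale mechanism appears in \cite{Janson}, and the weights in Section~\ref{sec:rank} come from Bogovski\u\i's formula \cite{Bog}.

\section{Two-phase flows with rough interfaces}\label{sec:model}
Let the bulk phases $\Omega^\pm(t)$ be complementary sets of finite perimeter, with reduced boundary $\Sigma(t)$ and normal $n_\Sigma$. Let $v=v^\pm$ in $\Omega^\pm(t)$, where $v^\pm\in L^1(J;W^{1,p})$ and $p>1$, and let the jump $\llbracket v\rrbracket$ be integrable over $\Sigma(t)$ and $J$. The mass balances in the bulk and at the interface combine to
\begin{equation}\label{mass}
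\partial_t\rho+\div(\rho v)=0\ \text{ in distributions},\qquad \kappa^{-1}\le\rho\le\kappa ,
\end{equation}
where the bounds are an assumption and $\rho$ is taken weakly continuous in $t$. The no-slip condition says that $\llbracket v\rrbracket$ is parallel to $n_\Sigma$. Hence
\[
Dv=\nabla v\,dx+(\llbracket v\rrbracket\cdot n_\Sigma)\;n_\Sigma\otimes n_\Sigma\;\mathcal H^{n-1}|_{\Sigma(t)} .
\]
The interfacial part is symmetric, so the skew part of $Dv$ lies in $L^1(J;L^p)$. We use nothing else about the interface.

In fact, only one property of symmetric matrices matters. A \emph{simple shear} is a matrix $a\otimes e\ne0$ with $a\cdot e=0$. We fix a linear subspace $\cL\subset\R^{n\times n}$ which contains no simple shear, the main example being the symmetric matrices. Matrices carry the Euclidean norm, and $\mathcal M$ denotes the Hardy--Littlewood maximal operator in $x$.

\begin{defi}
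A field $v\in L^1(J;BV(\T^n;\R^n))$ is \emph{admissible with constants $\kappa,K,S$} if \eqref{mass} holds for some $\rho$, and the component of $Dv$ orthogonal to $\cL$ is the sum of a function $\omega_1$ and a measure $\omega_2$ such that
\[
\int_J\big(|Dv|(\T^n)+\|\mathcal M\omega_1\|_{L^1}\big)\,dt\le K,\qquad |\omega_2|(J\times\T^n)\le S .
\]
\end{defi}

By the maximal theorem, the two-phase flows above are admissible with $S=0$ and
\[
K=C_{n,p}\int_J\|\nabla v\|_{L^p}\,dt+\int_J\int_{\Sigma(t)}|\llbracket v\rrbracket|\,d\mathcal H^{n-1}dt .
\]
The last term is the total volume created or destroyed by phase change. Neither the curvature nor the area of the interface enters. Any number of phases, shocks and Cantor parts of $Dv$ are allowed in the same way. If the phases do slip, $S$ records the total amount of slip.

\section{Co-moving cells and regular curves}
From now on $v$ is admissible. Constants, including those implicit in $\lesssim$, depend only on $n,\kappa,\cL$ unless stated otherwise. We write $\nu_t=|Dv(t,\cdot)|$ and $\nu=\nu_t\,dt$, and $v_s=v*\varphi_s$ with a standard mollifier supported in the ball $B_s$. By Poincar\'e's inequality,
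\begin{equation}\label{poinc}
|v_s(t,x)-v_r(t,y)|\lesssim r s^{-n}\,\nu_t(B_{3nr}(y))\quad\text{ for } s\le r,\ |x-y|\le 2nr .
\end{equation}
Let $N=|\log\varepsilon|$ be large, and assume $K\le N$. Choose a power of two $R\in[N^4,2N^4]$ and put
\[
M=R^{10n},\qquad \eta=M^{-1/2},\qquad \delta=M^{-10n},\qquad r_k=M^{-k},\qquad L=\log N .
\]
Let $k_*$ be the largest $k$ with $r_k\ge\varepsilon^{3/4}$; it is comparable to $N/L$. All radii used below are at least $\varepsilon$.

We construct cells of levels $0,\dots,k_*+2$. A cell $Q$ of level $k$ has a size $r_Q=r_k$, a time interval $I_Q=[t_Q^-,t_Q^+)$ and a centre $c_Q$ such that
\begin{equation}\label{clock}
\dot c_Q=v_{r_k}(t,c_Q)\ \text{ on } I_Q,\qquad \int_{I_Q}\nu_t\big(B_{3nr_k}(c_Q(t))\big)\,dt\le\delta r_k^n .
\end{equation}
As a set, $Q=\{(t,x):t\in I_Q,\ x\in Q(t)\}$. For $k\ge1$, $Q(t)$ is the axis-parallel cube with centre $c_Q(t)$ and side $(1-\eta)r_k$. For $k=0$ it is the whole torus; we obtain these cells by cutting $J$ into $O(N/\delta)$ intervals. The \emph{frame} of $Q$ is the coordinate $x-c_Q(t)$.

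Given $Q$ of level $k<k_*+2$, place a grid of mesh $r_{k+1}$ in its frame. The \emph{seam} of $Q$ is the part of $Q$ within distance $2\eta r_{k+1}$ of the grid hyperplanes. Averaging over translations, we choose the grid so that the seam has $\nu$-measure at most $4n\eta\,\nu(Q)$. Let $G$ be one of the $g_Q$ grid cubes contained in $Q(t)-c_Q(t)$, and let $y_G$ be its centre. Cut $I_Q$ into intervals over which $\nu_t(B_{4nr_{k+1}}(c_Q+y_G))$ has integral $\delta r_{k+1}^n$, except that the last integral may be smaller. Each interval carries a \emph{child} of $Q$, whose centre starts at the current position of $c_Q+y_G$.

\begin{lem}\label{cells}
The children satisfy \eqref{clock}, and the following hold.
\begin{enumerate}
\item[(i)] In the frame of $Q$, a child moves by at most $r_Q/M^4$. It stays inside its grid cube, at distance at least $\eta r_Q/(4M)$ from the faces. Moreover, $(1-C\eta)M^n\le g_Q\le M^n$.
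\item[(ii)] At any time, distinct cells of level $k\ge1$ are at least $\eta r_k/2$ apart.
\item[(iii)] The union $\cO$ of all seams has $\nu(\cO)\lesssim\eta N^2$, and $\nu$-almost every point outside $\cO$ lies in a cell of each level.
\item[(iv)] $\sum_Q r_Q^n\lesssim N^3/\delta$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{poinc} and \eqref{clock} for $Q$, the centre of a child moves by $O(\delta M^nr_Q)$ in the frame of $Q$. This gives \eqref{clock} for the child, (i) and (ii). A point of $Q$ which lies in no child is either in the seam of $Q$, or in a grid cube which meets the boundary of $Q$. In the second case it is in the seam of the parent of $Q$. This proves (iii). The balls used to cut the time intervals have bounded overlap. Hence the sum of $r_Q^n$ over one level exceeds that over the previous level by at most $CK/\delta$, which gives (iv).
\end{proof}

From here on all cells have level at least $1$. The \emph{strain} and the \emph{excess} of a cell are
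\[
\mu(Q)=\iint_Q Dv\in\R^{n\times n},\qquad
\ex(Q)=\sum_{Q'}|\mu(Q')|+\nu\Big(Q\setminus\bigcup_{Q'}Q'\Big)-|\mu(Q)|\ \ge0,
\]
where $Q'$ runs over the children of $Q$. The excesses telescope, so
\begin{equation}\label{exsum}
\sum_Q\ex(Q)\le K .
\end{equation}
A \emph{family with top $P$} is a set $\cF$ consisting of $P$ and some of its descendants, which contains the parent of each member other than $P$. Let $\cF'$ be the set of children of members which are not themselves members. Telescoping within $\cF$ gives
\begin{equation}\label{anti}
\sum_{Q\in\mathcal A}|\mu(Q)|\le V(\cF):=|\mu(P)|+\sum_{Q\in\cF}\ex(Q)
\end{equation}
for every set $\mathcal A\subset\cF$ of disjoint cells. Likewise, if $A$ is a unit matrix with $\mu(P)=|\mu(P)|A$, then
\begin{equation}\label{turn}
\sum_{Q\in\cF'}\big(|\mu(Q)|-A:\mu(Q)\big)\le\sum_{Q\in\cF}\ex(Q).
\end{equation}

For a curve $\gamma$ and an interval $I$, consider the tube
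\[
U_r(\gamma,I)=\{(t,x):t\in I,\ |x-\gamma(t)|\le r\}.
\]

\begin{defi}
An absolutely continuous curve $\gamma:J\to\T^n$ is \emph{regular} if, for all dyadic $r\in[\varepsilon,1]$,
\begin{gather*}
\int_J|\dot\gamma-v_r(t,\gamma)|\,dt\le N^3r,\\
\nu(U_r(\gamma,J))\le N^3r^n,\qquad \nu(U_r(\gamma,J)\cap\cO)\le N^4\eta r^n .
\end{gather*}
A regular curve \emph{visits} $Q$ if $\dist(\gamma(t),Q(t))\le r_Q/M$ for some $t\in I_Q$.
\end{defi}

\begin{lem}\label{visit}
Let $\gamma$ visit $Q$. Then $\gamma$ visits all ancestors of $Q$, and $\gamma-c_Q$ varies by at most $r_Q/M^3$ on $I_Q$. The children of $Q$ visited by $\gamma$ all come from one grid cube. Two cells visited by $\gamma$ are nested if their time intervals intersect.
\end{lem}
\begin{proof}
The first claim is clear. With $s=r_Q/M^4$, regularity, \eqref{poinc} and \eqref{clock} bound the variation of $\gamma-c_Q$ by $N^3s+C\delta M^{4n}r_Q$, as long as $|\gamma-c_Q|\le2nr_Q$. By continuity the bound holds on all of $I_Q$. The other claims now follow from Lemma~\ref{cells}(i) and (ii), because $1/M$ is much smaller than $\eta$.
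\end{proof}

\section{Averaging along regular curves}
Define $k(r)$ by $M^{3/2}\le r/r_{k(r)}<M^{5/2}$. A dyadic number $r$ with $5\le k(r)\le k_*$ is called a \emph{scale}. For a regular curve $\gamma$ and a closed interval $I$, let $\cQ_r(\gamma,I)$ be the set of cells of level $k(r)$ contained in $U_{2r}(\gamma,I)$. Given also a unit matrix $A$, put
\begin{align*}
a_r(\gamma,I)&=r^{-n}\sum_{Q\in\cQ_r(\gamma,I)}|\mu(Q)|, &
W_r&=\sum_{j=0}^{\log_2R}2^{-j}a_{2^{-j}r},\\
d_r(\gamma,I)&=r^{-n}\sum_{Q\in\cQ_r(\gamma,I)}\big|\mu(Q)-|\mu(Q)|A\big|, &
D_r&=\sum_{j=0}^{\log_2R}2^{-j}d_{2^{-j}r}.
\end{align*}
We use $W_r$ and $D_r$ only if both $r$ and $r/R$ are scales. These quantities are $O(N^3)$ and superadditive in $I$. By \eqref{clock} and Lemma~\ref{cells}(ii), for any fixed $t$,
\begin{equation}\label{onetime}
\text{the cells with $t\in\overline{I_Q}$ contribute $O(\delta)$ to $a_r$.}
\end{equation}
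Note also that $\gamma$ visits the \emph{fourth ancestor} of every $Q\in\cQ_r(\gamma,I)$, i.e.\ its ancestor of level $k(r)-4$.

The next two lemmas show that the motion near $\gamma$ is determined by the strains of these cells, however fast $Dv$ oscillates inside them.

\begin{lem}\label{basic}
Let $r$ be a scale. Let $H(t,z)$ be matrix valued, zero for $|z|\ge r$, with
\[
|H|\lesssim r^{-n},\qquad |\nabla H|\lesssim Rr^{-n-1},\qquad \int_I\|\partial_tH\|_\infty\,dt\lesssim Mr^{-n}.
\]
Let $H_Q$ be any value of $H(t,x-\gamma(t))$ on $Q$. Then
\[
\int_I\int H(t,x-\gamma(t)):Dv=\sum_{Q\in\cQ_r(\gamma,I)}H_Q:\mu(Q)+O(1/N).
\]
\end{lem}
\begin{proof}
Let $k=k(r)$. Points outside the cells of level $k$ lie in $\cO$ and contribute $O(N^4\eta)$. By regularity, the function
\[
\beta(t)=r^n\|\partial_tH\|_\infty+r^{-1}\sup_{|x-\gamma(t)|\le3r}|v_{r_k}(t,x)-\dot\gamma(t)|
\]
has integral at most $M^{3n}$. Cut $I$ into at most $M^{3n+1}$ intervals $I'$ with $\int_{I'}\beta\le1/M$. A cell of level $k$ which meets $U_{2r}(\gamma,I')$ moves by at most $r/M$ relative to $\gamma$ during $I'\cap I_Q$. Hence those among these cells for which $\overline{I_Q}$ contains an endpoint of $I'$ have total $\nu$-measure $O(\delta r^n)$. Summed over $I'$, they contribute $O(\delta M^{3n+1})$ to either side.

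Every other cell which meets $U_r(\gamma,I)$ belongs to $\cQ_r(\gamma,I)$, and $H(t,x-\gamma(t))$ oscillates on it by $O(r^{-n}R/M)$. The resulting error is $O(N^3R/M)$. On cells which do not meet $U_r(\gamma,I)$, the kernel vanishes.
\end{proof}

\begin{lem}\label{flux}
Let $r$ and $r/R$ be scales. Let $F(t,z)$ be a vector field, zero for $|z|\ge r/2$, with $|F|+r|\nabla F|\le1$ and $\int_I\|\partial_tF\|_\infty\,dt\le N^4$. Let $\varrho$ be one of the functions $1$, $\rho$, $\rho-\kappa^{-1}$, and put
\[
\mathcal I=r^{-n-1}\int_I\int\varrho(t,x)\,F(t,x-\gamma)\cdot\big(v(t,x)-\dot\gamma\big)\,dx\,dt .
\]
Then $|\mathcal I|\lesssim W_r+1/N$. If $F(t,z)\cdot Az\ge0$ for all $t,z$, then $-\mathcal I\lesssim D_r+1/N$.
\end{lem}
\begin{proof}
Let $s=r/R$. By regularity, replacing $v(t,x)-\dot\gamma$ by $v_s(t,x)-v_s(t,\gamma)$ changes $\mathcal I$ by $O(N^3/R)$. We write this difference as an integral of $Dv_s$ along a segment and obtain $\mathcal I=\iint H(t,x-\gamma):Dv+O(1/N)$, where
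\[
H(t,y)=r^{-n-1}\int\!\!\int_0^1\varrho(t,\gamma+z)\,F(t,z)\otimes z\;\varphi_s(y-\tau z)\,d\tau\,dz .
\]
This kernel is supported in $B_{3r/4}$, and the substitution $z\mapsto z/\tau$ gives
\[
|H|+s|\nabla H|\lesssim r^{-1}(|y|+s)^{1-n}.
\]
Regularity and Poincar\'e's inequality give $\iint_{U_r(\gamma,I)}|v-\dot\gamma|\lesssim N^3r^{n+1}$. Together with \eqref{mass}, this yields $\int_I\|\partial_tH\|_\infty\,dt\lesssim R^{n+2}r^{-n}$.

A nonnegative dyadic partition of unity now gives $H=\sum_{j=0}^{\log_2R}2^{-j}H_j$, where $H_j$ satisfies the assumptions of Lemma~\ref{basic} at scale $2^{-j}r$. This proves the first claim. If $F\cdot Az\ge0$, then $H_j:A\ge0$, hence $H_j:\mu(Q)\ge H_j:(\mu(Q)-|\mu(Q)|A)$. This proves the second one.
\end{proof}

\begin{lem}\label{two}
Let $r$ and $r/R$ be scales. Let $\gamma_1,\gamma_2$ be regular, and let $Z=\gamma_2-\gamma_1$ satisfy $|Z|\le r/8$ on $I$. Then $\int_I|\dot Z|\lesssim N^3r$ and, for $t,t'\in I$,
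\[
|Z(t)-Z(t')|\lesssim r\big(W_r(\gamma_1,I)+W_r(\gamma_2,I)+1/N\big).
\]
If $\xi$ is a unit vector with $A^{\sf T}\xi=0$, then $|\xi\cdot(Z(t)-Z(t'))|$ satisfies the same bound with $D_r$ in place of $W_r$.
\end{lem}
\begin{proof}
The first claim follows by comparing $\dot\gamma_i$ with $v_r(t,\gamma_i)$. For the others, write
\[
\xi\cdot\dot Z=\int\varphi_{r/4}(x-\gamma_1)\,\xi\cdot(v-\dot\gamma_1)\,dx-\int\varphi_{r/4}(x-\gamma_2+Z)\,\xi\cdot(v-\dot\gamma_2)\,dx
\]
and apply Lemma~\ref{flux} to both terms, with both signs of $\xi$.
\end{proof}

We now use the bounds on the density. Let $\cR$ be the compact set of unit matrices of rank one in $\cL$. Since $\cL$ contains no simple shear, the trace is bounded away from zero on $\cR$.

Put $\ell_k=M^2r_k$, and $w_r=\min\{r/\ell_k,\ell_k/r\}^{1/2}$ for $k=k(r)$. Given $\Lambda\ge2$ and two regular curves, a \emph{$k$-passage} is a closed interval $I$ on which $\ell_k\le|Z|\le\Lambda\ell_k$, with $|Z|=\ell_k$ at one endpoint and $|Z|=\Lambda\ell_k$ at the other. Here $5\le k\le k_*$. For a $k$-passage we set
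\begin{equation}\label{bold}
\mathbf a=\sum_{i=1,2}\ \sum_{k(r)=k}w_r\,a_r(\gamma_i,I),\qquad
\mathbf d=\sum_{i=1,2}\ \sum_{k(r)=k}w_r\,d_r(\gamma_i,I).
\end{equation}
Call $r$ \emph{central} if $R^{-2}\le r/\ell_k\le R^2$. The other scales contribute $O(N^3/R)=O(1/N)$ to $\mathbf a$. For a fixed power of two $c$, summing geometric series gives
\begin{equation}\label{central}
\sum_{r\text{ central}}w_rW_{cr}(\gamma_i,I)\le C_c\,\mathbf a,\qquad
\sum_{r\text{ central}}w_rD_{cr}(\gamma_i,I)\le C_c\,\mathbf d .
\end{equation}

\begin{prop}\label{stroke}
There are a power of two $\Lambda\ge2$ and $\theta_0>0$, depending only on $n,\kappa,\cL$, such that for large $N$ every $k$-passage and every $A\in\cR$ satisfy $\mathbf d>\theta_0(1+\mathbf a)$.
\end{prop}
\begin{proof}
Suppose that $\mathbf d\le\theta_0(1+\mathbf a)$, and let $\ell=\ell_k$. Only constants written $C_\Lambda$ may depend on $\Lambda$. Write $A=a\otimes e$ with unit vectors $a,e$, and put $\alpha=a\cdot e$ and $\Pi z=z-(e\cdot z)a/\alpha$. Then $\Pi$ is a projection onto $e^\perp$ with $\Pi A=0$. The quadratic form $\Theta(z)=|\Pi z|^2+(e\cdot z)^2$ is comparable to $|z|^2$, and $\nabla\Theta(z)\cdot Az=2\alpha(e\cdot z)^2$.

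We first bound $\mathbf a$. Let $r$ be central and $\gamma=\gamma_i$. Let $\chi\ge0$ be a smooth nonincreasing function of $\Theta(z)/r^2$ which equals $1$ on $B_{2r}$ and vanishes outside $B_{cr/2}$, where $c$ is a fixed power of two. By \eqref{mass}, with $\chi$ evaluated at $x-\gamma$,
\[
-\frac{d}{dt}\int\rho\chi=\kappa^{-1}\int\chi\,\div v-\int(\rho-\kappa^{-1})\nabla\chi\cdot(v-\dot\gamma).
\]
Multiply by $r^{-n}\sgn\alpha$ and integrate over $I$. The left-hand side is then $O(1)$. Lemma~\ref{basic} at scale $cr$ bounds the first term on the right from below by $a_r/C-Cd_{cr}-C/N$, because $\operatorname{tr}A=\alpha$. Since $-\sgn\alpha\,\nabla\chi\cdot Az\ge0$, Lemma~\ref{flux} bounds the second term from below by $-CD_{cr}-C/N$. Thus $a_r\lesssim1+D_{cr}$, and \eqref{central} gives $\mathbf a\lesssim1+\mathbf d$. For small $\theta_0$ we conclude that
\begin{equation}\label{ad}
\mathbf a\lesssim1,\qquad \mathbf d\lesssim\theta_0 .
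\end{equation}

By Lemma~\ref{two} at scale $8\Lambda\ell$, the vector $\Pi Z$ varies on $I$ by at most $C_\Lambda(\theta_0+1/N)\ell$. For $\theta_0$ small and $N$ large in terms of $\Lambda$, this is at most $\ell$. Hence $|\Pi Z|\lesssim\ell$ on $I$.

It remains to bound $e\cdot Z$, which we do by means of the mass in a cylinder between the two particles. Let $\zeta\ge0$ be a smooth bump function of integral one on $e^\perp$, and let $Y$ increase smoothly from $0$ to $1$ on $[-1,1]$ and be constant on either side. Put
\[
m(t)=\ell^{-n}\int\rho\;\zeta\Big(\frac{\Pi(x-\gamma_1)}{\ell}\Big)(Y_1-Y_2)\,dx,\qquad Y_i=Y\Big(\frac{e\cdot(x-\gamma_i)}{\ell}\Big).
\]
The integrand has one sign, so $|m|$ is comparable to $|e\cdot Z|/\ell$. By \eqref{mass},
\begin{align*}
\ell^{n+1}\dot m={}&\int\rho\,(Y_1-Y_2)\nabla\zeta\cdot\Pi(v-\dot\gamma_1)\\
&+\int\rho\,\zeta\,Y_1'\,e\cdot(v-\dot\gamma_1)-\int\rho\,\zeta\,Y_2'\,e\cdot(v-\dot\gamma_2).
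\end{align*}
We apply Lemma~\ref{flux} and \eqref{ad} on subintervals of $I$; the required time regularity follows from $\int_I|\dot Z|\le C_\Lambda N^3\ell$. The first term has scale $C\Lambda\ell$ around $\gamma_1$, and its field satisfies $F\cdot Az=0$. It changes $m$ by at most $C_\Lambda(\theta_0+1/N)\le1$. Since $|\Pi Z|\lesssim\ell$, the other two terms have scale $C\ell$ around $\gamma_1$ and $\gamma_2$, respectively. They change $m$ by $O(1)$.

Therefore $|Z|\le C\ell$ on $I$, with $C$ independent of $\Lambda$. Choosing $\Lambda>C$ first and $\theta_0$ afterwards, we reach a contradiction.
\end{proof}

\section{Cells with strain of higher rank}\label{sec:rank}
A gradient which points in a fixed direction of rank at least two is constant. We need a version of this fact with an error which is linear in the excess. For a cell $Q$ of level at most $k_*$ and one of its grid cubes $G$, let $m_G$ be the sum of $|\mu(Q')|$ over the children which come from $G$. Put
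\[
\ex^*(Q)=\ex(Q)+\sum_{Q'\text{ child}}\ex(Q')+\eta\,\nu(Q)+\nu(Q\cap\cO).
\]
By \eqref{exsum} and Lemma~\ref{cells}(iii),
\begin{equation}\label{exstar}
\sum_Q\ex^*(Q)\lesssim1+K,\qquad \Big|\sum_Gm_G-|\mu(Q)|\Big|\le\ex^*(Q).
\end{equation}

\begin{prop}\label{rank}
Let $\mu(Q)=|\mu(Q)|A\ne0$, where the second largest singular value of $A$ is at least $\theta_1>0$. Then
\[
\sum_G\Big(\sqrt{m_G}-\sqrt{|\mu(Q)|/g_Q}\Big)^2\le C_{\theta_1}L^2\ex^*(Q).
\]
\end{prop}
\begin{proof}
Constants in this proof depend on $\theta_1$. Pass to the frame of $Q$ and rescale its cube to $\mathsf C=[-\frac12,\frac12]^n$. Let $\Gamma$ and $\bar\nu$ be the images of $Dv|_Q$ and $\nu|_Q$ under the projection to $\mathsf C$. In the interior of $\mathsf C$, the measure $\Gamma$ is a gradient.

The projection of each grandchild $Q''$ has diameter $O(M^{-2})$. Define $\Gamma_0$ from $\Gamma$ by replacing the contribution of $Q''$ with an atom of weight $\mu(Q'')$ at a point of this projection. Define $\lambda$ from $\bar\nu$ in the same way, with weight $|\mu(Q'')|$. Then $o=\lambda-A:\Gamma_0$ is a positive measure of mass $\ex(Q)+\sum_{Q'}\ex(Q')$. Since $|B-|B|A|^2=2|B|(|B|-A:B)$ for every matrix $B$, every continuous matrix field $\Xi$ satisfies
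\begin{equation}\label{CS}
\Big|\int\Xi:(\Gamma_0-A\lambda)\Big|^2\le2\,o(\operatorname{supp}\Xi)\int|\Xi|^2\,d\lambda .
\end{equation}

Let $A=\sum\sigma_ia_i\otimes e_i$ be a singular value decomposition with $\sigma_1\ge\sigma_2\ge\theta_1$. For a $C^2$ vector field $u$ supported in $\mathsf C$, with components and derivatives taken in the basis $(e_i)$, put
\[
\Xi=\frac{a_1}{\sigma_1}\otimes\sum_{j\ge2}(\partial_ju_j\,e_1-\partial_1u_j\,e_j)
+\frac{a_2}{\sigma_2}\otimes(\partial_1u_1\,e_2-\partial_2u_1\,e_1).
\]
The rows of $\Xi$ are divergence free and $A:\Xi=\div u$. Thus $\int\Xi:\Gamma=0$ and
\begin{equation}\label{divu}
\int\div u\,d\lambda=\int\Xi:(A\lambda-\Gamma_0)+\int\Xi:(\Gamma_0-\Gamma).
\end{equation}

Let $\psi$ be the multiple of $\prod_i(1-4y_i^2)_+^4$ with integral one; it satisfies $|\nabla\psi|^2\lesssim\psi$. For $x\in\mathsf C$ and $\tau_0:=M^{-3/2}/10\le\tau\le1$, put
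\[
\psi_{x,\tau}(y)=\tau^{-n}\psi\big(x+(y-x)/\tau\big),\qquad f(x,\tau)=\int\psi_{x,\tau}\,d\lambda .
\]
The function $\psi_{x,\tau}$ is supported in $(1-\tau)x+\tau\mathsf C\subset\mathsf C$, and $f(x,1)=:f_1$ does not depend on $x$. We have $\tau\partial_\tau\psi_{x,\tau}=-\div u$ for $u=(y-x)\psi_{x,\tau}$, where $|\nabla u|^2\lesssim\tau^{-n}\psi_{x,\tau}$ and $|\nabla^2u|\lesssim\tau^{-n-1}$. Hence \eqref{CS} and \eqref{divu} give
\[
|\tau\partial_\tau f|\lesssim\sqrt{f\,o_\tau}+M^{-2}\tau^{-1}\bar\nu_\tau ,
\]
where $o_\tau(x)=\tau^{-n}o(B_{C\tau}(x))$ and $\bar\nu_\tau$ is defined likewise. Put $b(x)=\int_{\tau_0}^1M^{-2}\tau^{-2}\bar\nu_\tau\,d\tau$, so that $\int b\,dx\lesssim\eta\,\nu(Q)$. Differentiating $\sqrt{f+b}$ in $\tau$, we get
\[
\big|\sqrt{f(x,\tau_0)}-\sqrt{f_1}\big|\lesssim\int_{\tau_0}^1\sqrt{o_\tau(x)}\,\frac{d\tau}\tau+\sqrt{b(x)} .
\]
The square of the $L^2(\mathsf C)$-norm of the right-hand side is $O(L^2\ex^*(Q))$. With $f_G=\int_Gf(x,\tau_0)\,dx$, the triangle inequality in $L^2(G)$ therefore yields
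\begin{equation}\label{hell}
\sum_G\big(\sqrt{f_G}-\sqrt{f_1|G|}\big)^2\lesssim L^2\ex^*(Q).
\end{equation}

For $y\in\mathsf C$, the function $x\mapsto\psi_{x,\tau_0}(y)$ on $\R^n$ has integral $(1-\tau_0)^{-n}$ and is supported where $|x-y|_\infty\le2\tau_0$. If $y$ lies in the projection of a child, this support is inside the grid cube of that child, by Lemma~\ref{cells}(i). The part of $Q$ outside the children lies in $\cO$. Hence $\sum_G|f_G-m_G|\lesssim\ex^*(Q)$. As $(\sqrt x-\sqrt y)^2\le|x-y|$, we may replace $f_G$ by $m_G$ in \eqref{hell}. Finally, the triangle inequality in $\ell^2$ and \eqref{exstar} allow us to replace the constant $f_1|G|$ by $|\mu(Q)|/g_Q$.
\end{proof}

\section{Stability of the ODE from two-phase flow}
The main result compares two random curves which solve \eqref{IVP} approximately. They may depend on each other in any way.

\begin{theo}\label{main}
Let $v$ be admissible with constants $\kappa,K,S$, let $0<\varepsilon\le e^{-2}$ and $N=|\log\varepsilon|$. Let $\gamma_1,\gamma_2:J\to\T^n$ be random absolutely continuous curves. Assume, for $i=1,2$, that the law of $\gamma_i(t)$ has density at most $\kappa$ for every $t$, and that
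\[
\E\int_J|\dot\gamma_i-v(t,\gamma_i)|\,dt\le\varepsilon .
\]
Then, with $C$ depending only on $n$, $\kappa$ and $\cL$,
\[
\PP\Big(\min_J|\gamma_1-\gamma_2|\le\varepsilon^{1/2},\ \max_J|\gamma_1-\gamma_2|\ge\varepsilon^{1/4}\Big)
\le C(1+K)\frac{(\log N)^5}{N}+CS .
\]
\end{theo}

\noindent{\bf Proof.}
We may assume that $N$ is large and $K\le N$, since otherwise the claim is trivial. For each $r$, the three quantities in the definition of regularity have expectations $O(Nr)$, $O(Nr^n)$ and $O(\eta N^2r^n)$. By Markov's inequality, $\gamma_1$ and $\gamma_2$ are regular except with probability $O(1/N)$.

Take $\Lambda,\theta_0$ from Proposition~\ref{stroke}. A small $\theta>0$, depending only on $n,\kappa,\cL$, is fixed by the requirements in Steps 3 and 5. The constants in those requirements do not depend on $\theta$; all other constants may.

\medskip\noindent
{\bf Step 1.} \emph{Decomposition into families.}\\
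By compactness there is $\theta_1\in(0,\theta)$ such that every unit matrix $A$ has at least one of the following types, and we assign one to it.
\begin{enumerate}
\item[(I)] $\dist(A,\cL)\ge2\theta_1$.
\item[(II)] The second largest singular value of $A$ is at least $2\theta_1$.
\item[(III)] $\dist(A,\cR)\le\theta$.
\end{enumerate}
We partition the cells of levels $1,\dots,k_*$ into families $\cF(P)$. The cells of level $1$ are tops. Given a top $P$, write $\mu(P)=|\mu(P)|A_P$ with a unit matrix $A_P$, chosen of type I if $\mu(P)=0$. The type of $P$ is that of $A_P$. A descendant $Q$ is \emph{aligned} if $\mu(Q)\ne0$ and $|\mu(Q)-|\mu(Q)|A_P|\le\theta_1|\mu(Q)|$. A child of a member of $\cF(P)$, of level at most $k_*$, is admitted to $\cF(P)$ according to the rules below. If it is not admitted, it becomes a new top.

\emph{Type I.} A child is admitted if it is aligned.

\emph{Type II.} We compare the strain with a spatially uniform distribution $q$. Put $q(P)=|\mu(P)|$. For a child $Q'$ of $Q\in\cF(P)$ which comes from the grid cube $G$, put
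\[
q(Q')=\frac{q(Q)}{g_Q}\,\frac{|\mu(Q')|}{m_G},
\]
and $q(Q')=0$ if $m_G=0$. The child is admitted if it is aligned and $q(Q')/2\le|\mu(Q')|\le2q(Q')$.

\emph{Type III.} Let $j$ be the level of $P$, and let $\cS_P$ be the set of scales with $k(r)\ge j+4$. For any regular curve $\gamma$ which visits $P$, let $\sigma_P(\gamma)$ be the first $t\le t_P^+$ such that $a_r(\gamma,[t_P^-,t])\ge\theta$ for some $r\in\cS_P$. Let $\sigma_P(\gamma)=\infty$ if there is no such $t$. Put
\[
I_P(\gamma)=[t_P^-,\min\{\sigma_P(\gamma),t_P^+\}],\qquad
a_P^*(\gamma)=\max_{r\in\cS_P}a_r(\gamma,I_P(\gamma)),
\]
with $a_P^*=0$ if $\cS_P$ is empty. By \eqref{onetime}, $a_P^*\le2\theta$. A cell $Q\subset P$ is \emph{occupied} if it is visited by some regular curve $\gamma$ with $\sigma_P(\gamma)\ge t_Q^-$. This notion does not involve $\gamma_1,\gamma_2$, and it passes from a cell to its ancestors up to $P$. A child is admitted if it is aligned, or its level is less than $j+4$, or its fourth ancestor is occupied. By Lemma~\ref{visit}, it follows that
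\begin{equation}\label{inside}
\cQ_r(\gamma,I_P(\gamma))\subset\cF(P)\quad\text{ if $\gamma$ visits $P$ and $r\in\cS_P$.}
\end{equation}

A cell is called \emph{marginal} if it belongs to the first four levels of its family, or if its family has type III and it is neither aligned nor occupied. The fourth ancestor of a non-marginal cell lies in the same family. Every chain in a family contains at most eight marginal cells.

\medskip\noindent
{\bf Step 2.} \emph{The total strain of the families.}\\
Write $V(P)=V(\cF(P))$. We claim that
\begin{equation}\label{total}
\sum_{Q\text{ marginal}}|\mu(Q)|\le8\sum_{P\text{ top}}V(P)\lesssim L^2(1+K).
\end{equation}
The first inequality follows from \eqref{anti}. By \eqref{exsum}, it remains to bound $\sum_P|\mu(P)|$. The tops of level $1$ contribute at most $K$. A cell $Q$ which is not aligned satisfies $\theta_1^2|\mu(Q)|\le2(|\mu(Q)|-A_P:\mu(Q))$. Hence the tops which were rejected for this reason contribute $O(K)$, by \eqref{turn}.

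The remaining tops are aligned cells rejected by a family of type II. In such a family put $h=(\sqrt{|\mu|}-\sqrt q)^2$. For a member $Q$, let $\Delta=\sum_Gm_G-|\mu(Q)|$, and let $\mathsf H$ be the sum estimated in Proposition~\ref{rank}. Expanding the squares gives
\begin{align*}
\sum_{Q'\text{ child}}h(Q')&\le\sum_G\Big(\sqrt{m_G}-\sqrt{q(Q)/g_Q}\Big)^2\\
&=h(Q)+\Delta+\sqrt{q(Q)/|\mu(Q)|}\;(\mathsf H-\Delta)\ \le\ h(Q)+CL^2\ex^*(Q).
\end{align*}
Since $h(P)=0$, the sum of $h$ over $\cF(P)'$ is at most $CL^2\sum_{Q\in\cF(P)}\ex^*(Q)$. The tops in question satisfy $|\mu|\lesssim h$. Now \eqref{exstar} proves \eqref{total}.

\medskip\noindent
{\bf Step 3.} \emph{A weak type estimate.}\\
Let $P$ have type III, and let $\gamma,\gamma'$ visit $P$. Let $r\in\cS_P$ be such that $r/R$ is a scale. Then, on $I_P(\gamma)\cap I_P(\gamma')$,
\begin{equation}\label{static}
|\gamma-\gamma'|\text{ cannot be at most $4r$ at one time and at least $8r$ at another.}
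\end{equation}
Indeed, if $64r\in\cS_P$, Lemma~\ref{two} on an interval where the distance passes between $4r$ and $8r$ would give $4\le C(\theta+1/N)$. This is false for small $\theta$. If $64r\notin\cS_P$, then $64r\ge M^{-3/2}r_P$, and \eqref{static} follows from Lemma~\ref{visit}.

Set $a_P^*(\gamma)=0$ unless $\gamma$ is regular and visits $P$. We show that
\begin{equation}\label{weak}
\PP(a_P^*(\gamma_i)\ge\lambda)\lesssim L\,V(P)/\lambda\quad\text{ for }\lambda>0 .
\end{equation}
A given cell lies in $U_{2r}(\gamma_i,J)$ with probability $O(r^n)$. By \eqref{inside}, \eqref{anti} and Markov's inequality, any single scale contributes $O(V(P)/\lambda)$ to this probability. This takes care of the $O(L)$ scales for which $r/R$ is not a scale.

Consider now all curves $\gamma$ visiting $P$ for which $a_r(\gamma,I_P(\gamma))\ge\lambda$ at one of the other scales $r=r(\gamma)\in\cS_P$. By Vitali's lemma, we can select finitely many of them such that the closed balls $B_{8r}(\gamma(t_P^-))$ are disjoint and their triples contain the position at time $t_P^-$ of every such curve. By \eqref{static}, the tubes $U_{2r}(\gamma,I_P(\gamma))$ of the selected curves are disjoint. Thus \eqref{inside} and \eqref{anti} give $\lambda\sum r^n\le V(P)$. Since $\gamma_i(t_P^-)$ has bounded density, \eqref{weak} follows.

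By Lemma~\ref{visit}, $\gamma_i$ visits $P$ with probability $O(r_P^n)$. Integrating \eqref{weak} over $\delta^2\le\lambda\le2\theta$, we get $\E\,a_P^*(\gamma_i)\lesssim\delta^2r_P^n+L^2V(P)$. Lemma~\ref{cells}(iv) and \eqref{total} yield
\begin{equation}\label{fresh}
\E\sum_{P\text{ of type III}}a_P^*(\gamma_i)\lesssim L^4(1+K).
\end{equation}

\medskip\noindent
{\bf Step 4.} \emph{Most passages see only one family.}\\
Let $a_r^{\rm mar}$ be the contribution of the marginal cells to $a_r$. For regular $\gamma$ put
\begin{align*}
X(\gamma)={}&\sum_{r\text{ scale}}w_r\Big(a_r^{\rm mar}(\gamma,J)+r^{-n}|\omega_2|(U_{2r}(\gamma,J))\Big)+\int_J\mathcal M\omega_1(t,\gamma)\,dt\\
&+\sum_{\substack{P\text{ of type II}\\ \text{visited by }\gamma}}\frac{|\mu(P)|}{r_P^n}+\sum_{P\text{ of type III}}a_P^*(\gamma),
\end{align*}
and put $X(\gamma)=0$ otherwise. Let $\mathbf X=1+X(\gamma_1)+X(\gamma_2)$. The weights $w_r$ have bounded sum on each level, so \eqref{total} and \eqref{fresh} give
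\begin{equation}\label{EX}
\E\,\mathbf X\lesssim L^4(1+K)+k_*S .
\end{equation}

Fix an outcome for which both curves are regular and the event of the theorem occurs. For every $k$ with $\varepsilon^{1/2}\le\ell_k\le\varepsilon^{1/4}/\Lambda$, choose a $k$-passage $I_k$. These intervals are disjoint, and there are at least $cN/L$ of them. We estimate the contributions of various cells to the quantities $\mathbf a$ from \eqref{bold}, summed over all these passages.

The marginal cells contribute at most $\mathbf X$. For the rest of this step we consider only non-marginal cells.

A cell in a family of type I satisfies $\theta_1|\mu(Q)|\le|\omega_1+\omega_2|(Q)$. Since the passages are disjoint, these cells contribute $O(\mathbf X)$.

For type II, group the cells of $\cQ_r(\gamma_i,I_k)$ by their fourth ancestor $\hat Q$. By Lemmas~\ref{cells} and~\ref{visit}, the cells of one group lie in a fixed ball of radius $Cr$ in the frame of $\hat Q$. At each of the four subdivisions, a grid cube receives at most the fraction $2M^{-n}$ of $q$. Hence the sum of $q$ over the group is $O((r/r_{\hat Q})^nq(\hat Q))$, and the group contributes $O(q(\hat Q)/r_{\hat Q}^n)$ to $a_r$.

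For each $k$ and $i$, at most two of these ancestors have $I_{\hat Q}\not\subset I_k$, and they contribute $O(\delta)$. The others, for all $k$ together, are visited by $\gamma_i$ and have disjoint time intervals. The visited children of a member $Q$ come from one grid cube, so
\[
\sum_{Q'\text{ visited child}}\frac{q(Q')}{r_{Q'}^n}\le(1+C\eta)\frac{q(Q)}{r_Q^n}.
\]
Therefore the sum of $q(\hat Q)/r_{\hat Q}^n$ over these ancestors in $\cF(P)$ is at most $2|\mu(P)|/r_P^n$. Thus type II contributes $O(\mathbf X)$.

Finally, suppose that a cell of a family $\cF(P)$ of type III contributes to the passage $I_k$. Since $|Z|\le\Lambda\ell_k$, both curves visit its fourth ancestor. So both visit $P$, and the level of $P$ is at most $k-4$. Let $\sigma=\min_i\sigma_P(\gamma_i)$. Discard all passages which contain $\sigma$ or $t_P^+$ for some such $P$ with $\sigma<\infty$. There are at most $2\mathbf X/\theta$ of them. For a remaining passage and a top $P$ contributing to it, one of two cases occurs:
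\begin{enumerate}
\item[(a)] $I_k\cap\overline{I_P}\subset I_P(\gamma_1)\cap I_P(\gamma_2)$;
\item[(b)] $\sigma<\min I_k$ and $I_k\subset I_P$.
\end{enumerate}
In case (a), the contribution of $\cF(P)$ is $O(a_P^*(\gamma_1)+a_P^*(\gamma_2))$. By \eqref{static} with $r=\ell_k/8$, a given $P$ is in case (a) for at most one $k$. Hence case (a) contributes $O(\mathbf X)$.

For given $k$, at most one top is in case (b). Indeed, two such tops would be nested, say $P\subsetneq P'$. By Lemma~\ref{visit}, the fourth ancestor of every contributing cell lies in $P$, so no such cell belongs to $\cF(P')$.

We conclude that all but $C\mathbf X$ passages have the following property. Apart from cells whose total contribution to $\mathbf a$ is at most $\theta$, every contributing cell is an aligned or occupied member of a single family $\cF(P)$ of type III. Here $I_k\subset I_P$, and the level of $P$ is at most $k-4$.

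\medskip\noindent
{\bf Step 5.} \emph{No passage has this property.}\\
Suppose that $I_k$ has it. Until the last paragraph of this step, constants do not depend on $\theta$. If there is no such family, then $\mathbf a\le\theta$, which for small $\theta$ contradicts Lemma~\ref{two} at scale $8\Lambda\ell_k$.

Otherwise, let $\gamma=\gamma_i$, let $r$ be central, and let $a_r^{\rm occ}$ be the contribution of the occupied members of $\cF(P)$. We claim that
\begin{equation}\label{occ}
a_r^{\rm occ}(\gamma,I_k)\lesssim\theta\big(1+W_{64r}(\gamma,I_k)\big).
\end{equation}
Fix a small constant $c_1$. By superadditivity and \eqref{onetime}, we can cut $I_k$ into at most $1+W_{64r}(\gamma,I_k)/c_1$ intervals $I'$ with $W_{64r}(\gamma,I')\le2c_1$. Each cut loses $O(\delta)$ of $a_r$. So it suffices to show $a_r^{\rm occ}(\gamma,I')\lesssim\theta$.

Among the occupied cells in $\cQ_r(\gamma,I')$, take one, $Q$, with the latest starting time. It is visited by a regular curve $\gamma'$ with $\sigma_P(\gamma')\ge t_Q^-$, and $|\gamma-\gamma'|\le3r$ at time $t_Q^-$. The interval $I''=[\min I',t_Q^-]$ lies in $I_P(\gamma')$, hence $W_{64r}(\gamma',I'')\le4\theta$. For small $c_1$ and $\theta$, Lemma~\ref{two} shows that $|\gamma-\gamma'|\le6r$ throughout $I''$. Consequently,
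\[
a_r(\gamma,I'')\le4^na_{4r}(\gamma',I'')\le2\cdot4^n\theta .
\]
The time interval of every other occupied cell in $\cQ_r(\gamma,I')$ contains $t_Q^-$, so these cells contribute $O(\delta)$. This proves \eqref{occ}.

By \eqref{occ} and \eqref{central}, the occupied cells contribute $O(\theta(1+\mathbf a))$ to $\mathbf a$. Choose $A\in\cR$ with $|A-A_P|\le\theta$. The aligned cells satisfy $|\mu-|\mu|A|\le2\theta|\mu|$, and all cells satisfy $|\mu-|\mu|A|\le2|\mu|$. Hence $\mathbf d\le C\theta(1+\mathbf a)$. For $C\theta\le\theta_0$, this contradicts Proposition~\ref{stroke}.

Thus $\mathbf X\gtrsim N/L$ whenever both curves are regular and the event of the theorem occurs. Markov's inequality and \eqref{EX} finish the proof.\hfill$\Box$

\medskip
A \emph{regular flow} of a field is a measurable map $\Phi$ such that $t\mapsto\Phi^t(x_0)$ solves \eqref{IVP} for almost every $x_0$, and the images of Lebesgue measure under the maps $\Phi^t$ have uniformly bounded densities. Existence and uniqueness in the next statement are known from \cite{BB}; the estimate is the new part.

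\begin{cor}\label{flow}
Let $v$ be admissible with $S=0$, for instance a two-phase flow without slip as in Section~\ref{sec:model}. Then $v$ has a unique regular flow $\Phi$. Each $\Phi^t$ is invertible up to null sets and maps $\rho(0,\cdot)\,dx$ to $\rho(t,\cdot)\,dx$. Let $\Psi$ be a regular flow, with densities at most $\kappa$, of any field $\tilde v$. If $|h|+\|v-\tilde v\|_{L^1(J\times\T^n)}\le\varepsilon\le e^{-2}$, then
\[
\int_{\T^n}\max_{t\in J}|\Phi^t(x+h)-\Psi^t(x)|\,dx\le C(1+K)\frac{(\log|\log\varepsilon|)^5}{|\log\varepsilon|}.
\]
\end{cor}
\begin{proof}
By the superposition principle \cite{AC}, a nonnegative solution of the continuity equation with $\rho v\in L^1$ is, after normalization, the family of time marginals of a probability measure on solutions of $\dot x=v(t,x)$. Fix $t$, and draw two curves from this measure which agree at time $t$ and are conditionally independent given this position. Theorem~\ref{main}, with $\kappa^2$ in place of $\kappa$ and $\varepsilon\to0$, shows that they coincide almost surely. For $t=0$ this defines $\Phi$, and for general $t$ it shows that $\Phi^t$ is invertible.

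Now take $x$ uniformly distributed, $\gamma_1(t)=\Phi^t(x+h)$ and $\gamma_2(t)=\Psi^t(x)$. For small $\varepsilon$, Theorem~\ref{main} with $\kappa^2$ and $\kappa\varepsilon$ gives the estimate; otherwise it is trivial. Uniqueness follows, since $\kappa$ may be increased.
\end{proof}

Following \cite{Bressan}, let $G_0=\{0\le x_n<1/2\}$ and fix $\beta\in(0,1/2)$. The flow \emph{mixes to scale $\varepsilon$} if the co-moving volume $\Phi^T(G_0)$ occupies a fraction between $\beta$ and $1-\beta$ of every ball of radius $\varepsilon$.

\begin{cor}\label{mix}
There are $c,\varepsilon_0>0$, depending only on $n,\kappa,\cL,\beta$, with the following property. Let $v$ be admissible, and assume either that $S=0$, or that $v$ is smooth and $S\le c$. If the flow of $v$ mixes to scale $\varepsilon\le\varepsilon_0$, then
\[
K\ge c\,\frac{|\log\varepsilon|}{(\log|\log\varepsilon|)^5}.
\]
\end{cor}
\begin{proof}
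Choose $x$ uniformly in $\T^n$ and $y$ uniformly in $B_\varepsilon(x)$, and let $\gamma_1,\gamma_2$ be the pathlines which end at $x,y$. Their time marginals have densities at most $\kappa^2$. With probability at least $\beta^2$, we have $\gamma_1(0)\in G_0$ and $\gamma_2(0)\notin G_0$. The probability that $\gamma_1(0)$ is within $\varepsilon^{1/4}$ of $\partial G_0$ is $O(\varepsilon^{1/4})$. So the event in Theorem~\ref{main} has probability at least $\beta^2/2$, and the claim follows.
\end{proof}

Taking for $\cL$ the symmetric matrices gives \eqref{intro}. The corollary also shows that this bound persists under a small total amount of slip, with a threshold independent of $\varepsilon$. The factor $(\log|\log\varepsilon|)^5$ enters through the choice of $M$ and $1/\delta$ as powers of $|\log\varepsilon|$, which makes the averaging errors negligible on all levels at once. Whether \eqref{conj} holds without any loss for potential flows remains open.

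\end{document}
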